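\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dz}{\,\mathrm dz}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\dd}{\mathrm d}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\begin{document}
\title[Gradient potential estimates for porous medium equations]
{Gradient potential estimates for the porous medium and fast diffusion equations}
\author{Claude}
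\date{Autonomous unpublished manuscript}
\keywords{porous medium equation, fast diffusion, measure data, Riesz potentials, gradient estimates}

\begin{abstract}
We prove pointwise potential bounds for the spatial gradient of non-negative solutions to $\partial_tu-\Delta u^m=\mu$, where $\mu$ is a signed measure and $m>\frac{N-2}N$. They hold for $Du^\beta$ whenever $\beta$ exceeds the threshold for the Lipschitz continuity of powers of solutions to the homogeneous equation. For fast diffusion this means every $\beta>0$. We deduce sharp conditions on the datum for the integrability, boundedness and continuity of the gradient. In particular, for $\frac{N-2}N<m<1$ the flux $Du^m$ is locally bounded if the datum belongs to the Marcinkiewicz space $L^{N+1+\frac1m,\infty}$, and this exponent cannot be lowered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
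This paper is concerned with pointwise gradient bounds for non-negative solutions to
\begin{equation}\label{eq}
\partial_tu-\Delta u^m=\mu,\qquad\text{with } m>m_c:=\tfrac{N-2}{N},
\end{equation}
in $E_T:=E\times(0,T)$. Here $E\subset\R^N$ is open, $N\ge2$, and $\mu$ is a signed Radon measure. Solutions are understood in the sense of Definition~\ref{def:sol}, which includes energy solutions with integrable data and solutions obtained as limits of approximations.

Since solutions may vanish, one has to decide which power $u^\beta$ to differentiate. The choice is restricted already when $\mu=0$. Write $Q_\rho:=B_\rho\times(-\rho^2,0)$, and let $\alpha_*=\alpha_*(N,m)$ be the infimum of all $\alpha>0$ for which there is a constant $L$ such that
\begin{equation}\label{lip}
\|Dw^\alpha\|_{L^\infty(Q_{1/2})}\le L
\end{equation}
for every weak solution $0\le w\le1$ to $\partial_tw=\Delta w^m$ in $Q_1$. By Lemma~\ref{lem:alpha},
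\begin{equation}\label{alpha}
\begin{cases}
\alpha_*=0&\text{if } m_c<m\le1,\\
m-1\le\alpha_*<\infty&\text{if } m>1,\\
\alpha_*\le m-\frac12&\text{if } 1<m\le1+\frac1{\sqrt{N-1}}.
\end{cases}
\end{equation}
We show that every power above this threshold obeys a gradient potential estimate.

Fix $\beta>\alpha_*$, a Lebesgue point $z_o=(x_o,t_o)$ of $u$ with $u_o:=u(z_o)>0$, and a number $\lambda>0$. Set
\[
r_o:=\frac{u_o^\beta}{\lambda},\qquad
\theta_r:=\max\big\{u_o,(\lambda r)^{1/\beta}\big\},\qquad
\cQ_r:=B_r(x_o)\times\big(t_o-\theta_r^{1-m}r^2,\,t_o\big).
\]
Thus $\theta_r$ is the size that $u$ would have at distance $r$ from $x_o$ if $|Du^\beta|$ were of order $\lambda$. The \emph{intrinsic potential} of $\mu$ is
\begin{equation}\label{pot}
\sP^\lambda(R):=\int_0^{\min\{R,r_o\}}\sD(r)\,\frac{\dd r}{r}+\sup_{0<r\le R}\sD(r),
\qquad
\sD(r):=\theta_r^{\beta-1}\,\frac{|\mu|(\cQ_r)}{r^{N+1}}.
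\end{equation}
The oscillation and the size of $u$ are measured by
\[
\sE^\lambda(R):=\frac{\theta_R^\beta}{R}\fint_{\cQ_R}\Big[\frac{|u-u_o|}{\theta_R}+\frac{|u^m-u_o^m|}{\theta_R^m}\Big]\dz,
\qquad
\Phi^\lambda(R):=\fint_{\cQ_R}\Big[\frac{u}{\theta_R}+\frac{u^m}{\theta_R^m}\Big]\dz .
\]

\begin{theorem}\label{thm:main}
Let $m>m_c$ and $\beta>\alpha_*$. There exist $\eps_o\in(0,1)$ and $C\ge1$, depending only on $N,m,\beta$, such that the following holds. Let $u\ge0$ be a solution to \eqref{eq}, let $z_o$ be a Lebesgue point of $u$ and $Du^m$ with $u_o>0$, and let $\lambda,R>0$ satisfy $\cQ_R\Subset E_T$ and
\[
\sP^\lambda(R)\le\eps_o\lambda .
\]
Assume also one of the conditions
\[
\textup{(i)}\quad \sE^\lambda(R)\le\eps_o\lambda,
\qquad\qquad
\textup{(ii)}\quad R\ge r_o\ \text{ and }\ \Phi^\lambda(R)\le3 .
\]
Then
\[
|Du^\beta(z_o)|\le C\lambda .
\]
\end{theorem}

The restriction $u_o>0$ is immaterial, since $Du^\beta=0$ a.e.\ on $\{u=0\}$. For $m=\beta=1$ the quantities $\sP^\lambda$ and $\sE^\lambda$ do not depend on $\lambda$, and we recover the gradient bound for the heat equation by the caloric Riesz potential of order one. For $\beta=m$ and $\mu=\mu_o\otimes\dd t$ we have $\sD(r)=r^{1-N}|\mu_o|(B_r(x_o))$, the density in the elliptic Riesz potential. Notice that $\sD$ has to be summable only below the scale $r_o$. Above it, a bound on the supremum suffices.

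The dependence of the potential on the solution can be removed. For $\beta>\frac m2$ let
\begin{equation}\label{exp}
\beta_o:=\frac{(N+1)m+1}{N+2},\qquad
\gamma:=\begin{cases}\frac{(N+2)\beta+1-m}{2\beta-m}&\text{if }\beta\le\beta_o,\\[2pt] N+2&\text{if }\beta\ge\beta_o,\end{cases}
\qquad d:=2-\frac{N+2}{\gamma}.
\end{equation}
Then $\gamma>N+2$ and $d>1$ if $\beta<\beta_o$, while $d=1$ if $\beta\ge\beta_o$. Given a cylinder $Q_{2\rho}\Subset E_T$ with arbitrary vertex, define
\[
\sJ(x,t):=\int_{Q_{2\rho}\cap\{\tau<t\}}\frac{\dd|\mu|(y,\tau)}{\big(|x-y|^N(t-\tau)\big)^{1-\frac1\gamma}} .
\]

\begin{theorem}\label{thm:explicit}
Let $m>m_c$ and $\beta>\max\{\alpha_*,\frac m2\}$, and let $u\ge0$ be a solution to \eqref{eq}. There is $C=C(N,m,\beta)$ with the following properties.
\begin{enumerate}
\item[(a)] If $\beta\le\beta_o$, then
\[
|Du^\beta|\le C\,\sJ^{1/d}+C_o\qquad\text{a.e.\ in }Q_\rho,
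\]
where $C_o$ depends only on $N,m,\beta,\rho$ and an upper bound for $\int_{Q_{2\rho}}(u+u^m)\dz$.
\item[(b)] If $\beta>\beta_o$ and $u\le M$ in $Q_{2\rho}$ for some $M\ge1$, then
\[
|Du^\beta|\le CM^{\beta-\beta_o}\,\sJ+C\rho^{-1}M^{\beta+\frac12(1-m)_+}\qquad\text{a.e.\ in }Q_\rho .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:reg}
Let $m>m_c$ and $\beta>\max\{\alpha_*,\frac m2\}$, and let $u\ge0$ be a solution to \eqref{eq} with $\mu=f\in L^1_\loc(E_T)$.
\begin{enumerate}
\item[(a)] Let $1<q<\gamma$, and assume $q>\frac{N+2}2$ if $\beta>\beta_o$. Then
\begin{equation}\label{cz}
f\in L^q_\loc\quad\Longrightarrow\quad Du^\beta\in L^s_\loc,\qquad s:=\frac{d\gamma q}{\gamma-q}.
\end{equation}
\item[(b)] If $\beta\ge\beta_o$ and $f\in L^{N+2,1}_\loc$, then $Du^\beta$ is continuous.
\item[(c)] If $\beta<\beta_o$ and $f\in L^{\gamma,\infty}_\loc$, then $Du^\beta$ is locally bounded. It is continuous if $f\in L^\gamma_\loc$.
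\end{enumerate}
\end{theorem}

The most natural choice is the flux, $\beta=m$. If $m_c<m<1$, then $m<\beta_o$ and $\gamma=N+1+\frac1m$, so that
\begin{align*}
f\in L^q_\loc,\quad 1<q<N+1+\tfrac1m\quad&\Longrightarrow\quad Du^m\in L_\loc^{\frac{q(Nm+2)}{m(N+1-q)+1}},\\
f\in L^{N+1+\frac1m,\infty}_\loc\quad&\Longrightarrow\quad Du^m\in L^\infty_\loc .
\end{align*}
Both the critical exponent and the type of the critical space differ from those of the heat equation. By contrast, $Du$ itself is continuous in this range as soon as $f\in L^{N+2,1}_\loc$. If $1\le m\le1+\frac1{\sqrt{N-1}}$, then $f\in L^{N+2,1}_\loc$ makes the flux $Du^m$ continuous, also across the free boundary. This includes the Boussinesq equation $m=N=2$.

\subsection{Sharpness of results}
Theorem~\ref{thm:main} is false for $\beta<\alpha_*$. Indeed, let $\mu=0$ and $0\le u\le1$. Choose $K\geq1$ with $K^{-1}+K^{-m}\le\eps_o$, a small radius $R$ depending on $K$, and $\lambda=K^\beta/R$. Then (i) holds, and the conclusion is \eqref{lip} with $\alpha=\beta$. Hence, up to the endpoint $\beta=\alpha_*$, the potential estimate holds exactly when its special case $\mu=0$ does.

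For $m>1$ we do not treat this endpoint, and we do not determine $\alpha_*$, which is the problem of optimal regularity for the homogeneous equation. Some upper bound on $m$ is needed for the choice $\beta=m$. The focusing solutions of Aronson and Graveleau \cite{AG} satisfy $w^{m-1}=c|x|^{\eps_m}$ at the focusing time, with $\eps_m\to0$ as $m\to\infty$ by \cite{AGV}. Thus $\alpha_*>m$ for large $m$.

For $0<m<m_c$ the function $(c(T-t)|x|^{-2})^{1/(1-m)}$, with a suitable $c>0$, solves the homogeneous equation and is a limit of smooth solutions; see \cite[Chapter~5]{V2}. So Theorem~\ref{thm:explicit}\,(a) has no analogue below $m_c$.

Theorem~\ref{thm:reg} is sharp as well, by the examples in Section~\ref{sec:ex}. The exponent $s$ in (a) cannot be increased. In (b), no space $L^{N+2,\ell}$ with $\ell>1$ guarantees a bounded gradient. In (c), boundedness can fail for $f\in\bigcap_{q<\gamma}L^q$, and continuity can fail for $f\in L^{\gamma,\infty}$.

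\subsection{Novelty and significance}
Pointwise potential bounds for solutions of nonlinear equations go back to Kilpel\"ainen and Mal\'y \cite{KM}. For parabolic equations, bounds for the gradient were obtained by Duzaar and Mingione \cite{DM} in the uniformly parabolic case. Kuusi and Mingione \cite{KuM1} treated the degenerate $p$-Laplace equation by means of intrinsic potentials; see \cite{DZ} for the singular range and \cite{DKLN} for nonlocal equations. For the parabolic $p$-Laplacian the gradient is continuous if $f\in L^{N+2,1}$, independently of $p$ \cite{KuM2}.

For \eqref{eq}, the known potential estimates concern the solution itself. They are due to Liskevich and Skrypnik \cite{LS} and to B\"ogelein, Duzaar and Gianazza \cite{BDG1,BDG2}. Other results for the inhomogeneous equation include H\"older estimates \cite{AMU}, optimal Sobolev regularity for integrable data \cite{GST}, a small gain of gradient integrability \cite{GS1,GS2}, and differentiability of high powers of $u$ for smooth data \cite{NT}. To our knowledge, no potential estimate for the gradient and no sharp criterion on $f$ for a bounded gradient were available for any $m\ne1$.

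Gradient bounds are better understood when $\mu=0$. The range $m_c<m<1$ was settled by DiBenedetto, Kwong and Vespri \cite{DKV}. B\'enilan \cite{Ben} treated $(N-1)(m-1)^2<1$ by Bernstein's method; see \cite{W} for a local version and \cite{DS} for further developments. Sufficiently high powers of bounded solutions are Lipschitz continuous for every $m$; see Ivanov \cite{Iv} and the recent work of Sun and Yang \cite{SY}. Theorem~\ref{thm:main} carries such bounds over to measure data when $m>m_c$, at the cost of an arbitrarily small increase of the power.

Two features separate \eqref{eq} from the $p$-Laplace equation. First, constants cannot be subtracted from solutions. The geometry is therefore governed by the value of $u$ as well as by its slope, and it changes with the scale. Second, with measure data $u$ need not be bounded above, or away from zero, in any neighbourhood of $z_o$. So the equation cannot be regarded as uniformly parabolic near a point of positivity.

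\subsection{Strategy of proof}
We distinguish a degenerate and a non-degenerate regime, as is customary in the method of intrinsic scaling \cite{DGV}. They are joined by a stopping time argument.

At scales $r\ll r_o$, the solution is close to a positive constant in an integral sense. The truncation method of Boccardo and Gallou\"et \cite{BG} gives a reverse H\"older inequality that is \emph{linear} in the distance to that constant. The error made in linearizing $u^m$ is then superlinear in the distance. Hence it is summable over the scales, and $u$ can be compared with caloric functions without any pointwise bound. The same inequality gives a short proof of the zero-order estimate we need, by an iteration of the type used in \cite{KM,LS,BDG1}.

At scales $r\gg r_o$ we compare $u$ with a solution $w$ of the homogeneous equation by compactness, in the spirit of Caffarelli \cite{Caf}. Since $\beta>\alpha_*$, the function $w^\beta$ decays faster than linearly near its zeros. This gain absorbs the comparison error at each step, which is why no summability is needed there. The iteration stops at a radius comparable to $r_o$, where the first regime takes over.

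To pass to Lebesgue and Lorentz spaces, we normalize the datum by a power of the volume of the intrinsic cylinder instead of its radius. Such a normalization is used in \cite{ABDM} for the $p$-Laplace counterpart of \eqref{cz}. Here it makes the estimate independent of the shape of the cylinders and leads to the kernel of $\sJ$.

\section{Notation, definitions and tools}

\subsection{Notation}
We write $z=(x,t)$, $\dd z=\dd x\,\dd t$, and
\[
Q_r^{(\theta)}(z_o):=B_r(x_o)\times(t_o-\theta^{1-m}r^2,t_o),\qquad Q_r(z_o):=Q_r^{(1)}(z_o).
\]
The vertex is omitted when it is the origin or is clear from the context. Lebesgue points are taken with respect to the backward cylinders $Q_r(z_o)$. For a fixed $\theta$, the cylinders $Q_r^{(\theta)}(z_o)$ give the same notion. For $\xi\ge0$ and $k>0$ let
\[
\omega_\pm(\xi,k):=(\xi-k)_\pm+(\xi^m-k^m)_\pm,\qquad\omega:=\omega_++\omega_- .
\]
For a measure on $Q_1$ we use the dyadic Riesz potentials at the origin,
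\[
\sI_n(\mu):=\sum_{j=0}^\infty2^{j(N+2-n)}|\mu|(Q_{2^{-j}}),\qquad n=1,2 .
\]
The assumption $m>m_c$ is equivalent to
\begin{equation}\label{a}
a:=1-\tfrac N2(1-m)_+>0 .
\end{equation}

\subsection{Notion of solutions}
We work with entropy inequalities of the kind used in \cite{Car}.

\begin{definition}\label{def:sol}
A function $u\ge0$ with $u,u^m\in L^1_\loc(E_T)$ and $D\min\{u^m,n\}\in L^2_\loc(E_T)$ for all $n\in\mathbb N$ is a \emph{solution} if \eqref{eq} holds in distributions and
\begin{equation}\label{entropy}
\int h'(u^m)|Du^m|^2\varphi\dz\le\int\big[S(u)\,\partial_t\varphi+H(u^m)\Delta\varphi\big]\dz+\|h\|_\infty\int\varphi\,\dd|\mu|
\end{equation}
for all $0\le\varphi\in C_0^\infty(E_T)$ and all non-decreasing $h\in C^1(\R)$ such that $h'$ has compact support. Here $S'(\xi)=h(\xi^m)$ and $H'=h$.
\end{definition}

Every weak solution with $Du^m\in L^2_\loc$ and $\mu\in L^1_\loc$ satisfies \eqref{entropy}. To see this, test with a Steklov average of $h(u^m)\varphi$ and use the convexity of $S$.

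The class is also closed under approximation. Suppose that $u_i$ are solutions with data $\mu_i$, that $u_i\to u$ and $u_i^m\to u^m$ in $L^1_\loc$, and that $\mu_i\rightharpoonup\mu$ and $|\mu_i|\rightharpoonup|\mu|$, as is the case for mollified data. The right-hand side of \eqref{entropy} converges because $S$ and $H$ are Lipschitz. This bounds the gradients of the truncations in $L^2_\loc$, and the left-hand side is lower semicontinuous. So $u$ is a solution.

Lemma~\ref{lem:RH} will show that $Du^m\in L^1_\loc$. We set
\[
Du^\beta:=\tfrac\beta m\,u^{\beta-m}Du^m\ \text{ on }\{u>0\},\qquad Du^\beta:=0\ \text{ on }\{u=0\}.
\]
Truncating $u$ from above and below shows that this is the weak gradient of $u^\beta$ whenever both it and $u^\beta$ are locally integrable. This is the case in Theorem~\ref{thm:reg}.

If $u$ is a solution in $Q_r^{(\theta)}(z_o)$, then
\[
u_{\theta,r}(x,t):=\theta^{-1}u\big(x_o+rx,\,t_o+\theta^{1-m}r^2t\big)
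\]
is a solution in $Q_1$. Its datum $\mu_{\theta,r}$ satisfies
\begin{equation}\label{scale}
|\mu_{\theta,r}|\big(Q_\varrho^{(\vartheta)}\big)=\theta^{-1}r^{-N}|\mu|\big(Q^{(\vartheta\theta)}_{\varrho r}(z_o)\big)\qquad\text{whenever }Q_\varrho^{(\vartheta)}\subset Q_1 .
\end{equation}

\subsection{Tools}
A bounded solution with $\mu=0$ is a weak solution, in the usual sense, to
\begin{equation}\label{hom}
\partial_tw=\Delta w^m .
\end{equation}
We use three known facts about \eqref{hom}.
\begin{enumerate}
\item[(H1)] There are $\alpha_o\in(0,1)$ and $C$, depending on $N,m$, such that every weak solution $0\le w\le1$ in $Q_1$ satisfies
\[
|w(z_1)-w(z_2)|\le C\big(|x_1-x_2|+|t_1-t_2|^{1/2}\big)^{\alpha_o}\quad\text{in }Q_{3/4};
\]
see \cite{DGV}. In particular, $w$ extends continuously to $t=0$.
\item[(H2)] In $Q_{3/4}$ such a $w$ is the pointwise limit of positive classical solutions bounded by $2$, namely those with boundary values $w+\frac1n$; see \cite{DK,V1}.
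\item[(H3)] Let $m_c<m<1$. There is $C=C(N,m)$ such that if $w\ge0$ is a continuous weak solution, $w_o:=w(z_o)>0$, and its domain contains
\[
B_{Cr}(x_o)\times\big(t_o-w_o^{1-m}(Cr)^2,\ t_o+w_o^{1-m}(Cr)^2\big),
\]
then $|Dw(z_o)|\le Cw_o/r$; see \cite[Theorem~2.1]{DKV} or \cite[Theorem~1.1]{BDGLS}.
\end{enumerate}

The next lemma is essentially known \cite{Ben,DKV,Iv,SY,W}. We include a proof, in which a logarithmic factor added to B\'enilan's argument covers the endpoint $(N-1)(m-1)^2=1$.

\begin{lemma}\label{lem:alpha}
The exponent $\alpha_*$ satisfies \eqref{alpha}, and \eqref{lip} holds for every $\alpha>\alpha_*$.
\end{lemma}

\begin{proof}
Since $w\le1$, the bound \eqref{lip} passes from one exponent to all larger ones. By continuity of $w$, it suffices to verify it on $\{w>0\}$.

Let $m_c<m<1$. Continue $w$ to $B_{3/4}\times(0,\infty)$ by solving the Cauchy--Dirichlet problem with initial datum $w(\cdot,0)$ and zero lateral values. As $w_o\le1$, we may apply (H3) with a fixed radius, which gives $|Dw|\le Cw$ in $Q_{1/2}$. For $m=1$ one has $|Dw|\le Cw(1+\log\frac1w)$ by \cite[Theorem~1.1]{SZ}. In both cases $\alpha_*=0$.

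Let $m>1$. The travelling waves $w^{m-1}=c(x_1+c't)_+$ show that $\alpha_*\ge m-1$. Next let $z_o\in Q_{1/2}$ with $\theta:=w(z_o)>0$, and put $\alpha:=\frac1{\alpha_o}+\frac{m-1}2$ and $r:=c\theta^\alpha$. If $c=c(N,m)$ is small, (H1) gives $\frac12\le w_{\theta,r}\le\frac32$ in $Q_1$. The theory of uniformly parabolic equations \cite{LSU} yields $|Dw_{\theta,r}(0)|\le C$, that is, $|Dw^\alpha(z_o)|\le C$. Hence $\alpha_*<\infty$.

Finally let $m>1$ and $(N-1)(m-1)^2\le1$. By (H2) we may assume that $w$ is smooth with $0<w\le2$ in $Q_{3/4}$. Put
\[
v:=\int_1^w\frac{\xi^{m-\frac32}\,\dd\xi}{\sqrt{2-\log\xi}},\qquad
\chi:=w^{\frac12-m}\sqrt{2-\log w},\qquad
\ell:=\frac1{2(2-\log w)} .
\]
Then $\partial_tv=A\Delta v+B|Dv|^2$ with $A=mw^{m-1}$ and $B=A\chi(\frac12-\ell)$. Denoting derivatives with respect to $v$ by primes, we have
\[
w'=w\chi,\qquad A'=(m-1)A\chi,\qquad B'=-A\chi^2\big(\tfrac14+\ell^2\big).
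\]
The function $G:=|Dv|^2$ satisfies
\[
\tfrac12(\partial_tG-A\Delta G)=-A|D^2v|^2+A'G\Delta v+B'G^2+B\,Dv\cdot DG .
\]
At a point where $G>0$, choose coordinates with $Dv$ parallel to $e_1$. Then $Gv_{11}=\frac12Dv\cdot DG$, and for $j\ge2$,
\[
-Av_{jj}^2+A'Gv_{jj}\le\tfrac14(m-1)^2A\chi^2G^2 .
\]
Since $(N-1)(m-1)^2\le1$, we obtain
\[
\tfrac12(\partial_tG-A\Delta G)\le-A\chi^2\ell^2G^2+CA\chi\sqrt G\,|DG| .
\]
Let $\zeta$ be a cut-off function that equals $1$ on $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_{3/4}$. Consider a positive maximum of $F:=\zeta^2G$ over $\{t\le t_1\}$, where $t_1<0$. There $DG=-2GD\zeta/\zeta$ and $\partial_tF-A\Delta F\ge0$. As $A$ is bounded, this gives $A\chi^2\ell^2F\le CA\chi\sqrt F+C$. Therefore
\[
F\le\frac C{\chi^2\ell^4}+\frac C{A\chi^2\ell^2}\le Cw^{2m-1}(2-\log w)^3+Cw^m(2-\log w)\le C .
\]
So $|Dv|\le C$ in $Q_{1/2}$, which implies \eqref{lip} for every $\alpha>m-\frac12$.
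\end{proof}

In particular, $2\alpha+1-m>0$ for all $\alpha>\alpha_*$. Applied with $\alpha=\beta$, this shows that the cylinders $\cQ_r$ increase with $r$.

\begin{lemma}\label{lem:growth}
Let $\alpha>\alpha_*$ and let $0\le w\le M$ be a weak solution to \eqref{hom} in $Q_{1/4}$. Then, with $C=C(N,m,\alpha,M)$,
\[
w(x,t)\le C\Big[w(0,0)+|x|^{\frac1\alpha}+|t|^{\frac1{2\alpha+1-m}}\Big]\qquad\text{in }Q_{1/8}.
\]
\end{lemma}

\begin{proof}
By \eqref{lip} and scaling, $|Dw^\alpha|\le L$ in $Q_{1/8}$ for some $L=L(N,m,\alpha,M)\ge M^\alpha$. It therefore suffices to bound $h:=\max_{t\le\tau\le0}w^\alpha(0,\tau)$. Let the maximum be attained at $\tau_o$. We may assume $h>8w^\alpha(0,0)$. With $r:=h/(8L)\le\frac18$, we have in $B_r$
\[
w^\alpha(\cdot,0)\le\tfrac h4,\qquad w^\alpha(\cdot,\tau_o)\ge\tfrac h2,\qquad w^\alpha(\cdot,\tau)\le2h\quad\text{for }t\le\tau\le0 .
\]
Test \eqref{hom} with a standard mollifier $\phi_r(x)$ supported in $B_r$. This gives
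\[
c\,h^{\frac1\alpha}\le\int\big[w(x,\tau_o)-w(x,0)\big]\phi_r\dx\le\int_{\tau_o}^0\!\int w^m|\Delta\phi_r|\dz\le C|t|\,h^{\frac m\alpha-2}.
\]
Hence $h^{1/\alpha}\le C|t|^{1/(2\alpha+1-m)}$.
\end{proof}

\section{Comparison estimates}
In this section $u\ge0$ is a solution in $Q_1$, and constants depend only on $N$ and $m$, unless stated otherwise. We begin with the reverse H\"older inequality on which both comparison arguments rest.

\begin{lemma}\label{lem:RH}
There is $\sigma=\sigma(N,m)\in(0,1)$ such that the following holds for either sign. If $k\in[\frac12,2]$ and
\[
\int_{Q_1}\omega_\pm(u,k)\dz+|\mu|(Q_1)\le\sM\le A,
\]
then, with $C=C(N,m,A)$,
\[
\|\omega_\pm(u,k)\|_{L^{1+\sigma}(Q_{1/2})}+\|D(u^m-k^m)_\pm\|_{L^1(Q_{1/2})}\le C\,\sM .
\]
\end{lemma}

\begin{proof}
Since $m>m_c$, we can fix $\nu\in((1-m)_+,\frac2N)$ and then $\sigma\in(0,1)$ with
\begin{equation}\label{sigma}
\nu\ge2m\sigma,\qquad m(1-\sigma)+\nu\ge1+\sigma .
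\end{equation}
We may assume $\sM>0$. Put $Z:=(u-k)_\pm/\sM$ and $W:=(u^m-k^m)_\pm/\sM$.

Let $h$ be admissible in \eqref{entropy}, with $|h|\le1$ and $h=0$ outside $I:=\{\xi:(\xi-k^m)_\pm>0\}$. Normalize $S(k)=H(k^m)=0$, so that $0\le S(u)\le\sM Z$ and $0\le H(u^m)\le\sM W$. Take a cut-off function equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. Let $\varphi$ be its product with a non-increasing approximation of $\mathbf 1_{\{t<t_1\}}$. Varying $t_1$, we obtain
\[
\esssup_{-\frac14<t<0}\int_{B_{1/2}}S(u)\dx+\int_{Q_{1/2}}h'(u^m)|Du^m|^2\dz\le C\sM .
\]
First let $|h|$ increase to $\mathbf 1_I$. Then, in a second application, let $h'(\xi)$ increase to $\frac\sigma\sM(1+(\xi-k^m)_\pm/\sM)^{-1-\sigma}\mathbf 1_I(\xi)$. By monotone convergence,
\begin{equation}\label{energy}
\esssup_{-\frac14<t<0}\int_{B_{1/2}}Z\dx+\int_{Q_{1/2}}\frac{|DW|^2}{(1+W)^{1+\sigma}}\dz\le C .
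\end{equation}
As $\int_{Q_1}W\dz\le1$, the function $Y:=(1+W)^{(1-\sigma)/2}$ has norm at most $C$ in $L^2(-\frac14,0;W^{1,2}(B_{1/2}))$. Since $\nu<\frac2N$, the inequalities of H\"older and Sobolev give
\begin{align}
\int_{Q_{1/2}}&(1+W)^{1-\sigma}(1+Z)^\nu\dz\notag\\
&\le\esssup_t\Big[\int_{B_{1/2}}(1+Z)\dx\Big]^\nu\int_{-1/4}^0\|Y\|^2_{L^{\frac2{1-\nu}}(B_{1/2})}\,\dd t\le C .\label{mixed}
\end{align}

If $m\ge1$, then for all $\xi\ge0$,
\[
C^{-1}|\xi-k|\le|\xi^m-k^m|\le C\big(|\xi-k|+|\xi-k|^m\big).
\]
Because $\sM\le A$, this implies $Z\le CW$ and $1+W\le C(1+Z)^m$. If $m<1$, the roles of $\xi$ and $\xi^m$ are interchanged, and we get $W\le CZ$ and $(1+Z)^m\le C(1+W)$. In both cases \eqref{sigma} and \eqref{mixed} show that
\[
\int_{Q_{1/2}}(1+W+Z)^{1+\sigma}\dz\le C .
\]
Together with \eqref{energy} and the Cauchy--Schwarz inequality, this also gives $\int_{Q_{1/2}}|DW|\dz\le C$.
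\end{proof}

\begin{lemma}[Zero-order estimate]\label{lem:zero}
There are $\eps_1>0$ and $C$ such that the following holds for either sign. If the origin is a Lebesgue point of $u$ and
\[
\Lambda:=\int_{Q_1}\omega_\pm(u,1)\dz+\sI_2(\mu)\le\eps_1,
\]
then $(u(0)-1)_\pm\le C\Lambda\le\frac12$.
\end{lemma}

\begin{proof}
Let $k_0:=1$ and, with $L\ge1$ to be fixed, define recursively
\begin{gather*}
Y_j:=2^{j(N+2)}\int_{Q_{2^{-j}}}\omega_\pm(u,k_j)\dz,\qquad
\sM_j:=Y_j+2^{jN}|\mu|(Q_{2^{-j}}),\\
k_{j+1}:=k_j\pm L\sM_j .
\end{gather*}
Suppose that $k_j,k_{j+1}\in[\frac12,\frac32]$ and $0<\sM_j\le1$. We have $\omega_\pm(u,k_{j+1})\le\omega_\pm(u,k_j)$, and $\omega_\pm(u,k_j)\ge L\sM_j$ wherever $\omega_\pm(u,k_{j+1})>0$. Lemma~\ref{lem:RH}, applied to $u_{1,2^{-j}}$, thus yields
\[
Y_{j+1}\le C(L\sM_j)^{-\sigma}\sM_j^{1+\sigma}\le\tfrac12\sM_j
\]
for a suitable $L=L(N,m)$. The inequality $Y_{j+1}\le\frac12\sM_j$ is trivial if $\sM_j=0$. If it holds for all $j<n$, then summation gives $\sum_{j\le n}\sM_j\le2\Lambda$. With $\eps_1:=1/(4L)$ we get $\sM_n\le1$ and $|k_{n+1}-1|\le2L\Lambda\le\frac12$, so the inequality holds for $j=n$ as well.

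By induction, $\sum_j\sM_j\le2\Lambda$. Hence $Y_j\to0$, and $k_j$ converges to some $k_\infty$ with $|k_\infty-1|\le2L\Lambda$. Since the origin is a Lebesgue point, $(u(0)-k_\infty)_\pm=0$.
\end{proof}

The smallness required in Lemma~\ref{lem:zero} can be achieved by rescaling at a high level. Let $u$ be a solution in $Q_{2\rho}$, let $z_o\in Q_\rho$ and $K\ge1$, and put
\begin{equation}\label{RK}
R_K:=\rho K^{-\frac12(1-m)_+},\qquad\bar m:=\max\{1,m\}.
\end{equation}
Then $Q^{(K)}_{R_K}(z_o)\subset Q_\rho(z_o)\subset Q_{2\rho}$. A change of variables gives, with $a>0$ from \eqref{a},
\begin{equation}\label{high}
\tfrac12\int_{Q_1}\omega_+(u_{K,R_K},1)\dz\le\int_{Q_1}u_{K,R_K}^{\bar m}\dz\le\frac{K^{-a}}{\rho^{N+2}}\int_{Q_{2\rho}}u^{\bar m}\dz .
\end{equation}

\begin{lemma}\label{lem:sup}
Let $q>\frac{N+2}2$, and let $u$ be a solution in $Q_{2\rho}$ with $\mu=f$ and
$\|u+u^m\|_{L^1(Q_{2\rho})}+\|f\|_{L^q(Q_{2\rho})}\le A$. Then $u\le C(N,m,q,\rho,A)$ a.e.\ in $Q_\rho$.
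\end{lemma}

\begin{proof}
The $L^q(Q_1)$-norm of the datum of $u_{K,R_K}$ is at most
\[
K^{-m}R_K^2\big(K^{1-m}R_K^{N+2}\big)^{-\frac1q}A\le CK^{-a}A .
\]
Since $q>\frac{N+2}2$, H\"older's inequality gives $\sI_2(\mu_{K,R_K})\le CK^{-a}A$. By \eqref{high} and Lemma~\ref{lem:zero}, there is $K=K(N,m,q,\rho,A)$ such that $u(z_o)\le2K$ at every Lebesgue point $z_o\in Q_\rho$.
\end{proof}

\begin{lemma}[Comparison with caloric functions]\label{lem:first}
There are $\eps_2>0$ and $C$ such that the following holds. If the origin is a Lebesgue point of $Du^m$ and
\[
\Lambda:=\int_{Q_1}\omega(u,1)\dz+\sI_1(\mu)\le\eps_2,
\]
then $|Du^m(0)|\le C\Lambda$.
\end{lemma}

\begin{proof}
Let $p:=\sqrt{1+\sigma}\in(1,2)$ and $c_k:=mk^{m-1}$. For $k>0$ and $b\in\R^N$ define
\[
X(k,b;\varrho):=\varrho^{-N-3}\int_{Q_\varrho}\big[|u-k-b\cdot x|+|u^m-k^m-c_k\,b\cdot x|\big]\dz .
\]

\emph{Step 1: one step of excess decay.} Let $k\in[\frac34,\frac54]$ and put
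\[
X:=X(k,b;1),\qquad\sM:=X+|b|+|\mu|(Q_1),\qquad\mathsf e:=|\mu|(Q_1)+\sM^p .
\]
We claim that there are constants $\bar\eps\in(0,1]$, $C$ and $\delta\in\{2^{-n}:n\ge2\}$ such that, if $\sM\le\bar\eps$, one can find $k',b'$ with
\begin{equation}\label{onestep}
|k'-k|+|b'-b|\le C(X+\mathsf e),\qquad X(k',b';\delta)\le\tfrac12X+C\mathsf e .
\end{equation}

The linearization error $g:=u^m-k^m-c_k(u-k)$ satisfies
\[
|g|\le C\min\{\omega(u,k),\omega(u,k)^2\}\le C\omega(u,k)^p .
\]
Since $\int_{Q_1}\omega(u,k)\dz\le C\sM$, Lemma~\ref{lem:RH} gives $\|g\|_{L^p(Q_{1/2})}\le C\sM^p$. The function $U:=u-k-b\cdot x$ solves
\[
\partial_tU-c_k\Delta U=\mu+\Delta g .
\]
Let $\Gamma$ be the fundamental solution of $\partial_t-c_k\Delta$, and set
\[
V:=\Gamma*(\mathbf 1_{Q_{1/2}}\mu)+\Delta\big(\Gamma*(\mathbf 1_{Q_{1/2}}g)\big).
\]
The operator $g\mapsto\Delta(\Gamma*g)$ is bounded on $L^p(\R^{N+1})$; see \cite[Chapter~IV]{LSU}. Hence $\|V\|_{L^1(Q_{1/2})}\le C\mathsf e$.

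Now $U-V$ solves the homogeneous linear equation in $Q_{1/2}$, and its $L^1$-norm there is at most $X+C\mathsf e$. So it is smooth up to $t=0$. Let $k'-k$ and $b'-b$ be its value and its spatial gradient at the origin. Interior estimates give the first inequality in \eqref{onestep} and
\begin{equation}\label{exc1}
\int_{Q_\delta}|u-k'-b'\cdot x|\dz\le C\delta^{N+4}X+C\mathsf e\qquad\text{for }\delta\le\tfrac14 .
\end{equation}
In particular $|k'-k|+|b'|\le C\sM$, so $k'\in[\frac12,2]$ if $\bar\eps$ is small. Moreover,
\begin{align*}
u^m-k'^m-c_{k'}b'\cdot x&=g+c_k(u-k'-b'\cdot x)\\
&\quad+\big[k^m+c_k(k'-k)-k'^m\big]+(c_k-c_{k'})\,b'\cdot x,
\end{align*}
and the terms in the last line are bounded by $C\sM^2\le C\mathsf e$. With \eqref{exc1} we arrive at $X(k',b';\delta)\le C\delta X+C\delta^{-N-3}\mathsf e$. Fixing $\delta$ with $C\delta\le\frac12$ proves the claim.

\emph{Step 2: iteration.} Let $\varrho_j:=\delta^j$, $k_0:=1$ and $b_0:=0$. Write
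\[
X_j:=X(k_j,b_j;\varrho_j),\qquad\mu_j:=\varrho_j^{-N-1}|\mu|(Q_{\varrho_j}),\qquad\sM_j:=X_j+|b_j|+\mu_j .
\]
Then $X_0+\sum_j\mu_j\le\Lambda$. Suppose that $k_j\in[\frac34,\frac54]$ and $\sM_j\le\bar\eps$. Apply Step~1 to $u_{1,\varrho_j}$ and the pair $(k_j,\varrho_jb_j)$, for which $\sM=\varrho_j\sM_j$. Scaling back, we find $k_{j+1},b_{j+1}$ with
\begin{align*}
X_{j+1}&\le\tfrac12X_j+C\big(\mu_j+\varrho_j^{p-1}\sM_j^p\big),\\
\varrho_j^{-1}|k_{j+1}-k_j|+|b_{j+1}-b_j|&\le C\big(X_j+\mu_j+\varrho_j^{p-1}\sM_j^p\big).
\end{align*}
If this has been done for all $j\le n$, then summation and $\sum_j\varrho_j^{p-1}<\infty$ yield
\[
|k_{n+1}-1|+\sM_{n+1}\le C_*\Big(\Lambda+\max_{j\le n}\sM_j^p\Big),
\]
with $C_*\ge1$ independent of $n$. Choose $\eps_2$ such that $(2C_*\eps_2)^p\le\eps_2$ and $2C_*\eps_2\le\min\{\bar\eps,\frac14\}$. By induction, $|k_j-1|+\sM_j\le2C_*\Lambda$ for all $j$. Lemma~\ref{lem:RH}, applied to $u_{1,\varrho_j}$ at the level $k_j$, now gives
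\[
\fint_{Q_{\varrho_j/2}}|Du^m|\dz\le C\sM_j\le C\Lambda .
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

The second comparison estimate needs no smallness of $u$. It is important that it controls the value at the vertex.

\begin{lemma}[Comparison with the homogeneous equation]\label{lem:approx}
There is $M_o=M_o(N,m)$ such that for all $\kappa,\xi>0$ one can find $\eps=\eps(N,m,\kappa,\xi)>0$ for which the following holds. Suppose that the origin is a Lebesgue point of $u$ and that
\[
\fint_{Q_1}(u+u^m)\dz\le3,\qquad|\mu|(Q_\varsigma)\le\eps\varsigma^{N+\kappa}\quad\text{for }0<\varsigma\le1 .
\]
Then there is a weak solution $0\le w\le M_o$ to \eqref{hom} in $Q_{1/4}$ with
\[
|u(0)-w(0)|+\int_{Q_{1/4}}\big[|u-w|+|u^m-w^m|\big]\dz\le\xi .
\]
\end{lemma}

\begin{proof}
Let $M_o$ be the bound from Lemma~\ref{lem:sup} for $q=N+2$, $\rho=\frac14$ and $A=3|Q_1|$. Suppose that the assertion fails for solutions $u_i$ whose data $\mu_i$ satisfy the hypothesis with $\eps_i\to0$.

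By Lemma~\ref{lem:RH} with $k=1$, the functions $u_i$ and $u_i^m$ are bounded in $L^{1+\sigma}(Q_{1/2})$, and $Du_i^m$ is bounded in $L^1(Q_{1/2})$. So spatial translations are continuous in $L^1_\loc$ on $u_i^m$, uniformly in $i$. The same holds for $u_i$, because these functions are equi-integrable and the $\frac1m$-th power is uniformly continuous on bounded sets. Thus the spatial mollifications $u_i*\phi_r$ approximate $u_i$ in $L^1_\loc$, uniformly in $i$. For fixed $r$ they are bounded in $BV_\loc(Q_{1/2})$, by the equation. It follows that a subsequence of $u_i$ converges a.e.\ to some $w$. By equi-integrability,
\[
u_i\to w\quad\text{and}\quad u_i^m\to w^m\qquad\text{in }L^1(Q_{1/2}).
\]
The limit is a solution with datum zero. By Lemma~\ref{lem:sup} we have $w\le M_o$ in $Q_{1/4}$, and by (H1) it is continuous up to the origin.

To reach a contradiction, it remains to show that $u_i(0)\to w(0)$. Let $K>w(0)$, and choose $r$ such that $Q_r^{(K)}\subset Q_{1/8}$ and $w<K$ there. Then
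\[
\int_{Q_1}\omega_+\big((u_i)_{K,r},1\big)\dz\to0 .
\]
Since $Q^{(K)}_{2^{-j}r}\subset Q_{2^{-j}}$, formula \eqref{scale} gives
\[
\sI_2\big((\mu_i)_{K,r}\big)\le K^{-1}r^{-N}\eps_i\sum_j2^{-j\kappa}\to0 .
\]
Lemma~\ref{lem:zero} yields $\limsup_iu_i(0)\le K$. If $0<K<w(0)$, the same argument with $\omega_-$ yields $\liminf_iu_i(0)\ge K$. Hence $u_i(0)\to w(0)$.
\end{proof}

\section{Proof of the gradient estimate}
Here we establish Theorem~\ref{thm:main}. Constants may now depend on $\beta$ as well.

\subsection{The non-degenerate regime}
Let $0<r\le r_o$ and $\cQ_r\Subset E_T$. Then $\theta_{r'}=u_o$ for all $r'\le r$, and therefore
\[
\fint_{Q_1}\omega(u_{u_o,r},1)\dz=\frac r{u_o^\beta}\,\sE^\lambda(r),\qquad
\sI_1(\mu_{u_o,r})=\frac r{u_o^\beta}\sum_{j=0}^\infty\sD(2^{-j}r)\le\frac{Cr}{u_o^\beta}\,\sP^\lambda(r).
\]
In the last step we bounded the term $j=0$ by the supremum in \eqref{pot}, and the remaining terms by the integral. Furthermore, $|Du^\beta(z_o)|=\frac\beta m\,u_o^\beta r^{-1}|Du_{u_o,r}^m(0)|$. By Lemma~\ref{lem:first} there is $\eps_3=\eps_3(N,m)\in(0,1)$ such that
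\begin{equation}\label{nondeg}
r\le r_o\ \text{ and }\ \sE^\lambda(r)+\sP^\lambda(r)\le\eps_3\frac{u_o^\beta}r
\quad\Longrightarrow\quad
|Du^\beta(z_o)|\le C\big[\sE^\lambda(r)+\sP^\lambda(r)\big].
\end{equation}

We require $\eps_o\le\frac12\eps_3$. If (i) holds and $R\le r_o$, then $\lambda\le u_o^\beta/R$, and the theorem follows from \eqref{nondeg}. If (i) holds and $R\ge r_o$, then $\Phi^\lambda(R)\le2+\sE^\lambda(R)/\lambda\le3$. It thus remains to treat case (ii).

\subsection{A Morrey bound on standard cylinders}
For $r\ge r_o$ we abbreviate $u_r:=u_{\theta_r,r}$ and $\mu_r:=\mu_{\theta_r,r}$. Then
\[
\theta_r^\beta=\lambda r,\qquad u_r(0)=u_o/\theta_r\le1,\qquad\fint_{Q_1}(u_r+u_r^m)\dz=\Phi^\lambda(r).
\]
We claim that there is $\kappa=\kappa(N,m,\beta)>0$ with
\begin{equation}\label{morrey}
|\mu_r|(Q_\varsigma)\le\lambda^{-1}\sP^\lambda(r)\,\varsigma^{N+\kappa}\qquad\text{for }0<\varsigma\le1 .
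\end{equation}
For $\varrho\in(0,1]$ let $\vartheta:=\theta_{\varrho r}/\theta_r$, so that $\varrho^{1/\beta}\le\vartheta\le1$. By continuity we can choose $\varrho\in[\varsigma,1]$ with $\vartheta^{(1-m)_+}\varrho^2=\varsigma^2$. Then $Q_\varsigma\subset Q_\varrho^{(\vartheta)}\subset Q_1$, and \eqref{scale} gives
\[
|\mu_r|(Q_\varsigma)\le\frac{|\mu|(\cQ_{\varrho r})}{\theta_rr^N}
=\frac{\sD(\varrho r)}\lambda\,\vartheta^{1-\beta}\varrho^{N+1}
=\frac{\sD(\varrho r)}\lambda\,\varsigma^N\vartheta^{a-\beta}\varrho .
\]
Now $\vartheta^{a-\beta}\varrho\le\varrho^{\min\{1,a/\beta\}}$ and $\varrho^{2+(1-m)_+/\beta}\le\varsigma^2$. Hence \eqref{morrey} holds with
\[
\kappa:=\frac{2\min\{a,\beta\}}{2\beta+(1-m)_+}.
\]

\subsection{Decay in the degenerate regime}
Only the case $\tau=1$ of the next lemma is needed for Theorem~\ref{thm:main}. Small values of $\tau$ will give the continuity of the gradient.

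\begin{lemma}\label{lem:decay}
For every $\tau\in(0,1]$ there are $\delta_\tau,\eps^*_\tau\in(0,\frac12]$, depending only on $N,m,\beta,\tau$, such that the following holds. If $\cQ_r\Subset E_T$ and
\[
u_o\le\eps^*_\tau(\lambda r)^{1/\beta},\qquad\Phi^\lambda(r)\le3,\qquad\sP^\lambda(r)\le\eps^*_\tau\lambda,
\]
then
\[
u_o^\beta\le\tau\lambda\,\delta_\tau r\qquad\text{and}\qquad\Phi^{\tau\lambda}(\delta_\tau r)\le3 .
\]
Moreover, the cylinder in the definition of $\Phi^{\tau\lambda}(\delta_\tau r)$ is contained in $\cQ_r$.
\end{lemma}

\begin{proof}
Fix $\alpha\in(\alpha_*,\beta)$. We shall choose $\delta$, then $\xi$, then $\eps^*_\tau$. Put $\vartheta:=(\tau\delta)^{1/\beta}$ and $Q':=Q_\delta^{(\vartheta)}$. The radius of $Q'$ is $\tau^{-1}\vartheta^\beta$ and its length is $\tau^{-2}\vartheta^{2\beta+1-m}$, so $Q'\subset Q_{1/8}$ for small $\delta$.

Let $\eps^*_\tau\le\min\{\frac12,\xi,\vartheta\}$ be so small that, in view of \eqref{morrey}, Lemma~\ref{lem:approx} applies to $u_r$ with this $\xi$. The resulting solution $w$ satisfies $w(0)\le2\xi$. By Lemma~\ref{lem:growth},
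\[
w\le C\xi+C(\tau)\Big[\vartheta^{\frac\beta\alpha}+\vartheta^{\frac{2\beta+1-m}{2\alpha+1-m}}\Big]\qquad\text{in }Q' .
\]
Both exponents are larger than $1$. Fix $\delta=\delta_\tau$ so small that the second term is at most $\frac12\vartheta$. Then fix $\xi$ with $C\xi\le\frac12\vartheta$ and $\xi(\vartheta^{-1}+\vartheta^{-m})\le|Q'|$. It follows that $w\le\vartheta$ in $Q'$, and
\[
\fint_{Q'}\Big[\frac{u_r}\vartheta+\frac{u_r^m}{\vartheta^m}\Big]\dz\le2+\frac{\xi(\vartheta^{-1}+\vartheta^{-m})}{|Q'|}\le3 .
\]
Since $u_o\le\vartheta\theta_r=(\tau\lambda\delta r)^{1/\beta}$, the left-hand side equals $\Phi^{\tau\lambda}(\delta r)$.
\end{proof}

\subsection{Stopping time argument}
Assume (ii). Let $\delta:=\delta_1$ and $\eps_*:=\eps^*_1$ be the constants of Lemma~\ref{lem:decay} for $\tau=1$, and fix
\[
\eps_o:=\min\{\eps_*,\tfrac12\eps_3\}.
\]
Put $R_j:=\delta^jR$. Since $u_o>0$, there is a first index $n\ge0$ with
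\[
u_o>\eps_*(\lambda R_n)^{1/\beta}.
\]
The potential $\sP^\lambda$ is non-decreasing in the radius. So Lemma~\ref{lem:decay} applies successively to $R_0,\dots,R_{n-1}$, and
\begin{equation}\label{stop}
R_j\ge r_o\quad\text{and}\quad\Phi^\lambda(R_j)\le3\qquad\text{for }0\le j\le n .
\end{equation}
At the stopping radius we have $c:=u_{R_n}(0)=(r_o/R_n)^{1/\beta}\in(\eps_*,1]$.

\subsection{The final gradient estimate}
Let $\eta\in(0,\eps_*^\beta]$ be so small that $Q_\eta^{(c)}\subset Q_{1/8}$ for all $c\in(\eps_*,1]$. Put $\bar r:=\eta R_n$. Then
\[
\eta\,r_o\le\bar r\le r_o .
\]
Given $\xi\in(0,1)$, we decrease $\eps_o$ so that Lemma~\ref{lem:approx} applies to $u_{R_n}$ with this $\xi$. This is possible by \eqref{morrey} and \eqref{stop}, and it does not affect the previous steps. Let $w$ be the resulting solution, so that $|w(0)-c|\le\xi$. Using (H1) for $w$, and writing $m_1:=\min\{1,m\}$, we obtain
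\[
\frac{\bar r}{u_o^\beta}\,\sE^\lambda(\bar r)=\fint_{Q_\eta^{(c)}}\omega\Big(\frac{u_{R_n}}c,1\Big)\dz
\le C\big[\eta^{\alpha_om_1}+\xi^{m_1}+\xi\eta^{-N-2}\big].
\]
Here $C=C(N,m,\beta)$, because $c\in(\eps_*,1]$. We fix first $\eta$ and then $\xi$ so that the right-hand side is at most $\frac12\eps_3$. This determines $\eps_o$ in terms of $N,m,\beta$.

Since $\bar r\le r_o$, we also have $\sP^\lambda(\bar r)\le\eps_o\lambda\le\frac12\eps_3u_o^\beta/\bar r$. Therefore \eqref{nondeg} applies at the radius $\bar r$ and gives
\[
|Du^\beta(z_o)|\le C\,\frac{u_o^\beta}{\bar r}=C\lambda\,\frac{r_o}{\bar r}\le\frac C\eta\,\lambda .
\]
Theorem~\ref{thm:main} is proved.\qed

\section{Consequences and examples}

\subsection{Proof of Theorem~\ref{thm:explicit}}
The exponents in \eqref{exp} satisfy
\[
d+\tfrac{N+2}\gamma=2,\qquad\beta d=m+\tfrac{1-m}\gamma+(\beta-\beta_o)_+ .
\]
Consequently, for all $\theta,r>0$,
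\begin{equation}\label{identity}
\frac{\theta^{\beta-1}}{r^{N+1}}=\theta^{(\beta-\beta_o)_+}\Big(\frac r{\theta^\beta}\Big)^{d-1}\big(\theta^{1-m}r^{N+2}\big)^{\frac1\gamma-1}.
\end{equation}
With $V_r:=\theta_r^{1-m}r^{N+2}=|\cQ_r|/|B_1|$ this becomes
\begin{equation}\label{volume}
\sD(r)=\theta_r^{(\beta-\beta_o)_+}\lambda^{1-d}\min\Big\{1,\frac r{r_o}\Big\}^{d-1}\,V_r^{\frac1\gamma-1}|\mu|(\cQ_r).
\end{equation}

Let $z_o\in Q_\rho$ be a Lebesgue point of $u$ and $Du^m$ with $u_o>0$ and $\sJ(z_o)<\infty$. On $Q_r^{(\theta)}(z_o)$ we have $|x_o-y|^N(t_o-\tau)<\theta^{1-m}r^{N+2}$. Hence, whenever this cylinder lies in $Q_{2\rho}$,
\begin{equation}\label{cyl}
\big(\theta^{1-m}r^{N+2}\big)^{\frac1\gamma-1}|\mu|\big(Q_r^{(\theta)}(z_o)\big)\le\sJ(z_o).
\end{equation}
Suppose that $\cQ_R\subset Q_{2\rho}$. For $r<r_o$ we have $\dd V_r/V_r=(N+2)\,\dd r/r$. So the same inclusion and Fubini's theorem give
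\[
\int_0^{\min\{R,r_o\}}V_r^{\frac1\gamma-1}|\mu|(\cQ_r)\frac{\dd r}r\le C\,\sJ(z_o).
\]
Together with \eqref{volume} and \eqref{cyl}, this shows that
\begin{equation}\label{PJ}
\sP^\lambda(R)\le C\,\theta_R^{(\beta-\beta_o)_+}\lambda^{1-d}\,\sJ(z_o).
\end{equation}
For $K\ge1$ let $R_K$ be as in \eqref{RK}, and put $\lambda_K:=K^\beta/R_K=\rho^{-1}K^{\beta+\frac12(1-m)_+}$.

\emph{Proof of (b).} Let $\lambda\ge\lambda_M$ and $R:=M^\beta/\lambda\le R_M$. Since $u\le M$, we have
\begin{equation}\label{bounded}
R\ge r_o,\qquad\theta_R=M,\qquad\cQ_R\subset Q_{2\rho},\qquad\Phi^\lambda(R)\le2 .
\end{equation}
This does not use $\beta>\beta_o$. In case (b) we have $d=1$, so by \eqref{PJ} Theorem~\ref{thm:main} applies with $\lambda=\lambda_M+C\eps_o^{-1}M^{\beta-\beta_o}\sJ(z_o)$.

\emph{Proof of (a).} Here we first have to bound $u_o$. By \eqref{scale}, \eqref{identity} and \eqref{cyl},
\[
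\varrho^{-N}|\mu_{K,R_K}|(Q_\varrho)\le(\varrho/\lambda_K)^d\,\sJ(z_o)\qquad\text{for }0<\varrho\le1,
\]
and so $\sI_2(\mu_{K,R_K})\le C\lambda_K^{-d}\sJ(z_o)$. By \eqref{high} there is $K_o\ge1$, depending on the same quantities as $C_o$, such that for all $K\ge K_o$
\[
\int_{Q_1}\omega_+(u_{K,R_K},1)\dz\le\tfrac12\eps_1,\qquad\fint_{Q_1}u_{K,R_K}^{\bar m}\dz\le1 .
\]
Define $K\ge K_o$ by $\lambda_K=\lambda_{K_o}+C_1\sJ(z_o)^{1/d}$, where $C_1=C_1(N,m,\beta)$ is large. Then Lemma~\ref{lem:zero} gives $u_o\le2K$.

Now take $\lambda:=\lambda_{2K}$ and $R:=R_{2K}$. Then $R\ge r_o$ and $\theta_R=2K$. Jensen's inequality gives $\Phi^\lambda(R)\le2$, and \eqref{PJ} gives $\sP^\lambda(R)\le\eps_o\lambda$ if $C_1$ is large enough. Theorem~\ref{thm:main} yields $|Du^\beta(z_o)|\le C\lambda_{2K}\le C\lambda_K$.\qed

\subsection{Proof of Theorem~\ref{thm:reg}}
Fix $Q_{2\rho}\Subset E_T$, and restrict $f$ to this cylinder.

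\emph{Integrability.} Let $\frac1{q_*}=\frac1q-\frac1\gamma$. By the Hardy--Littlewood--Sobolev inequality, convolution with $|x|^{-N(1-1/\gamma)}$ maps $L^q(\R^N)$ to $L^{q_*}(\R^N)$, and convolution with $|t|^{-(1-1/\gamma)}$ maps $L^q(\R)$ to $L^{q_*}(\R)$. Minkowski's inequality then gives $\|\sJ\|_{L^{q_*}}\le C\|f\|_{L^q}$. Since $s=dq_*$, assertion (a) follows from Theorem~\ref{thm:explicit}. For $\beta>\beta_o$ we use here that $u$ is locally bounded, by Lemma~\ref{lem:sup}.

\emph{Boundedness.} In cases (b) and (c) we have $f\in L^{N+2}_\loc$. So Lemma~\ref{lem:sup} gives $u\le M$ in $Q_{2\rho}$ for some $M\ge1$. Let $f^*$ be the decreasing rearrangement of $f$, and put
\[
F(V):=V^{\frac1\gamma-1}\int_0^Vf^*(\varsigma)\,\dd\varsigma,\qquad
\Psi(V):=\begin{cases}\displaystyle\int_0^VF(\varsigma)\frac{\dd\varsigma}\varsigma&\text{in case (b)},\\[8pt]
\displaystyle\sup_{0<\varsigma\le V}F(\varsigma)&\text{in case (c)}.\end{cases}
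\]
The assumptions on $f$ say that $\Psi$ is finite, and in both cases $F\le C\Psi$. Moreover, $\Psi(V)\to0$ as $V\to0$ in case (b), and also in case (c) if $f\in L^\gamma$.

We have $V_r^{1/\gamma-1}|\mu|(\cQ_r)\le CF(V_r)$. We insert this in \eqref{volume}. In case (b) we integrate using $\dd V_r/V_r=(N+2)\,\dd r/r$. In case (c) we use instead that $(r/r_o)^{d-1}$ is integrable on $(0,r_o)$ with respect to $\dd r/r$, as $d>1$. The result is
\begin{equation}\label{PPsi}
\sP^{\lambda}(r)\le CM^{(\beta-\beta_o)_+}\lambda^{1-d}\,\Psi\Big((\lambda r)^{\frac{1-m}\beta}r^{N+2}\Big)
\end{equation}
for all $\lambda,r$ with $u_o^\beta\le\lambda r\le M^\beta$ and $\cQ_r\subset Q_{2\rho}$. The right-hand side does not depend on $z_o$.

Let $R:=M^\beta/\lambda$. We can now fix $\lambda\ge\lambda_M$, independently of $z_o\in Q_\rho$, such that $\sP^\lambda(R)\le\eps_o\lambda$. By \eqref{bounded} and Theorem~\ref{thm:main}, $|Du^\beta|\le C\lambda$ a.e.\ in $Q_\rho$.

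\emph{Continuity on the positivity set.} Since $u^\beta$ is bounded and Lipschitz in $x$, the function $u$ is H\"older continuous in $x$. Testing the equation with a spatial mollifier $\phi_r$ gives, locally,
\[
\big|(u*\phi_r)(x,t+h)-(u*\phi_r)(x,t)\big|\le Chr^{-2}+Cr^{-N}(r^Nh)^{\frac{N+1}{N+2}}.
\]
The choice $r=h^{1/3}$ shows that $u$ is H\"older continuous in $t$ as well. In the open set $\{u>0\}$ it is a weak solution to
\[
\partial_tu-\operatorname{div}(\mathsf a\,Du)=f,\qquad\mathsf a:=mu^{m-1},
\]
with a positive, locally H\"older continuous coefficient and $f\in L^{N+2,1}_\loc$. Solutions of such equations have a continuous spatial gradient; this is the case $p=2$ of \cite{KuM2}. So $Du^\beta$ is continuous in $\{u>0\}$.

\emph{Continuity at the zero set.} Assume that $\Psi(V)\to0$ as $V\to0$. Keep $\lambda$ and $R$ as above, let $R_j=\delta^jR$ be the radii of the stopping time argument, and let $\tau\in(0,1)$. Choose $j$ so large that the right-hand side of \eqref{PPsi} is at most $\eps^*_\tau\lambda$ for the pair $(\lambda,R_j)$, and at most $\eps_o\tau\lambda$ for the pair $(\tau\lambda,\delta_\tau R_j)$. Let $z_o\in Q_\rho$ satisfy
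\[
0<u_o\le\min\{\eps_*,\eps^*_\tau\}\,(\lambda R_j)^{1/\beta}.
\]
Then $j$ is smaller than the stopping index, and \eqref{stop} gives $\Phi^\lambda(R_j)\le3$. By Lemma~\ref{lem:decay}, condition (ii) of Theorem~\ref{thm:main} holds for the pair $(\tau\lambda,\delta_\tau R_j)$. Hence $|Du^\beta(z_o)|\le C\tau\lambda$.

Thus $Du^\beta(z_o)\to0$ as $u(z_o)\to0$, uniformly in $Q_\rho$. Since $u$ is continuous and $Du^\beta=0$ on $\{u=0\}$, the gradient is continuous in $Q_\rho$.\qed

\subsection{Examples}\label{sec:ex}
First let $\max\{\alpha_*,\frac m2\}<\beta\le\beta_o$. Fix $q\in(1,\gamma)$, and let $s>1$ be as in \eqref{cz}, so that $\frac ds=\frac1q-\frac1\gamma$. For large $j$ let $V_j:=2^{-j}$ and $1\le\lambda_j\le V_j^{-1/s}$. Define $\theta_j,r_j$ by
\[
\theta_j^\beta=\lambda_jr_j,\qquad\theta_j^{1-m}r_j^{N+2}=V_j .
\]
Since $\beta>m-1$, and by \eqref{identity}, we have
\begin{equation}\label{bumps}
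r_j^{N+2+\frac{1-m}\beta}\le\lambda_jV_j\le V_j^{1-\frac1s},\qquad
\theta_jr_j^N=\lambda_j^dV_j^{1-\frac1\gamma}\le V_j^{1-\frac1q}.
\end{equation}
So the radii $r_j$ decay geometrically. The lengths $\theta_j^{1-m}r_j^2$ do too, as they are at most $r_j^{2a}$ if $m\le1$, and at most $r_j$ if $m>1$. We may therefore place pairwise disjoint cylinders $Q^{(\theta_j)}_{r_j}(z_j)$ in $E_T$ that shrink to a single interior point.

Take $0\le\psi\in C_0^\infty(Q_1)$, $\psi\not\equiv0$, such that all positive powers of $\psi$ are smooth. Let
\[
u_j(x,t):=\theta_j\,\psi\Big(\frac{x-x_j}{r_j},\frac{t-t_j}{\theta_j^{1-m}r_j^2}\Big),\qquad f_j:=\partial_tu_j-\Delta u_j^m .
\]
The $L^1$-norms of $u_j$, $u_j^m$ and $f_j$ are at most $C\theta_jr_j^N$, which is summable by \eqref{bumps}. Hence $u:=\sum_ju_j$ is a solution with datum $f:=\sum_jf_j$. Moreover,
\[
|f_j|\le C\theta_j^mr_j^{-2}=C\lambda_j^dV_j^{-1/\gamma},\qquad
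\|Du_j^\beta\|_{L^{\tilde s}}=c(\tilde s)\,\lambda_jV_j^{1/\tilde s}\quad\text{for }1\le\tilde s\le\infty .
\]
Three choices of $\lambda_j$ give the examples.
\begin{itemize}
\item If $\lambda_j=j^{-2}V_j^{-1/s}$, then $f\in L^q$, but $Du^\beta\notin L^{\tilde s}_\loc$ for every $\tilde s>s$.
\item If $\lambda_j=j$, then $f\in L^{\tilde q}$ for every $\tilde q<\gamma$, but $Du^\beta$ is not locally bounded.
\item If $\lambda_j=1$, then $f\in L^{\gamma,\infty}$, but $Du^\beta$ is discontinuous.
\end{itemize}

For $\beta\ge\beta_o$ the obstructions are those of the heat equation. We work near the origin, write $\varrho:=(|x|^4+t^2)^{1/4}$, and define $f$ by the equation. For $\frac{N+2}2<q<N+2$, the function
\[
u=1+\varrho^{2-\frac{N+2}q}\big/\log\tfrac1\varrho
\]
has $|f|\le C\varrho^{-(N+2)/q}/\log\frac1\varrho\in L^q$, while $Du^\beta\notin L^{\tilde s}$ for $\tilde s>\frac{q(N+2)}{N+2-q}$. The function
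\[
u=1+x_1\log\log\tfrac1\varrho
\]
has $|f|\le C/(\varrho\log\frac1\varrho)\in L^{N+2,\ell}$ for every $\ell>1$, while $Du^\beta$ is unbounded.

\begin{thebibliography}{99}

\bibitem{ABDM} P.~Andrade, V.~B\"ogelein, F.~Duzaar, K.~Moring, \emph{Calder\'on--Zygmund estimates for parabolic $p$-Laplacian systems with non-divergence form right-hand sides}, arXiv:2604.21727.

\bibitem{AMU} D.~J.~Ara\'ujo, A.~F.~Maia, J.~M.~Urbano, \emph{Sharp regularity for the inhomogeneous porous medium equation}, J. Anal. Math. 140 (2020).

\bibitem{AGV} D.~G.~Aronson, O.~Gil, J.~L.~V\'azquez, \emph{Limit behaviour of focusing solutions to nonlinear diffusions}, Comm. Partial Differential Equations 23 (1998).

\bibitem{AG} D.~G.~Aronson, J.~Graveleau, \emph{A self-similar solution to the focusing problem for the porous medium equation}, European J. Appl. Math. 4 (1993).

\bibitem{Ben} Ph.~B\'enilan, \emph{Evolution equations and accretive operators}, lecture notes, University of Kentucky, 1981.

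\bibitem{BG} L.~Boccardo, T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).

\bibitem{BDG1} V.~B\"ogelein, F.~Duzaar, U.~Gianazza, \emph{Porous medium type equations with measure data and potential estimates}, SIAM J. Math. Anal. 45 (2013).

\bibitem{BDG2} V.~B\"ogelein, F.~Duzaar, U.~Gianazza, \emph{Very weak solutions of singular porous medium equations with measure data}, Commun. Pure Appl. Anal. 14 (2015).

\bibitem{BDGLS} V.~B\"ogelein, F.~Duzaar, U.~Gianazza, N.~Liao, C.~Scheven, \emph{H\"older continuity of the gradient of solutions to doubly non-linear parabolic equations}, arXiv:2305.08539.

\bibitem{Caf} L.~A.~Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989).

\bibitem{Car} J.~Carrillo, \emph{Entropy solutions for nonlinear degenerate problems}, Arch. Ration. Mech. Anal. 147 (1999).

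\bibitem{DK} P.~Daskalopoulos, C.~E.~Kenig, \emph{Degenerate Diffusions}, European Mathematical Society, 2007.

\bibitem{DS} N.~David, F.~Santambrogio, \emph{New Lipschitz estimates and long-time asymptotic behavior for porous medium and fast diffusion equations}, arXiv:2308.01041.

\bibitem{DGV} E.~DiBenedetto, U.~Gianazza, V.~Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

\bibitem{DKV} E.~DiBenedetto, Y.~C.~Kwong, V.~Vespri, \emph{Local space-analyticity of solutions of certain singular parabolic equations}, Indiana Univ. Math. J. 40 (1991).

\bibitem{DKLN} L.~Diening, K.~Kim, H.-S.~Lee, S.~Nowak, \emph{Gradient estimates for parabolic nonlinear nonlocal equations}, arXiv:2409.18059.

\bibitem{DZ} H.~Dong, H.~Zhu, \emph{Gradient estimates for singular parabolic $p$-Laplace type equations with measure data}, arXiv:2111.03050.

\bibitem{DM} F.~Duzaar, G.~Mingione, \emph{Gradient estimates via non-linear potentials}, Amer. J. Math. 133 (2011).

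\bibitem{GST} B.~Gess, J.~Sauer, E.~Tadmor, \emph{Optimal regularity in time and space for the porous medium equation}, Anal. PDE 13 (2020).

\bibitem{GS1} U.~Gianazza, S.~Schwarzacher, \emph{Self-improving property of degenerate parabolic equations of porous medium-type}, Amer. J. Math. 141 (2019).

\bibitem{GS2} U.~Gianazza, S.~Schwarzacher, \emph{Self-improving property of the fast diffusion equation}, J. Funct. Anal. 277 (2019).

\bibitem{Iv} A.~V.~Ivanov, \emph{Gradient estimates for doubly nonlinear parabolic equations}, Zap. Nauchn. Sem. POMI 233 (1996).

\bibitem{KM} T.~Kilpel\"ainen, J.~Mal\'y, \emph{The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994).

\bibitem{KuM1} T.~Kuusi, G.~Mingione, \emph{Riesz potentials and nonlinear parabolic equations}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem{KuM2} T.~Kuusi, G.~Mingione, \emph{Borderline gradient continuity for nonlinear parabolic systems}, Math. Ann. 360 (2014).

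\bibitem{LSU} O.~A.~Lady\v zenskaja, V.~A.~Solonnikov, N.~N.~Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, American Mathematical Society, 1968.

\bibitem{LS} V.~Liskevich, I.~I.~Skrypnik, \emph{Pointwise estimates for solutions to the porous medium equation with measure as a forcing term}, Israel J. Math. 194 (2013).

\bibitem{NT} Q.~H.~Nguyen, L.~X.~Truong, \emph{Higher regularity of homogeneous gradient compositions for $p$-Laplace-type equations}, arXiv:2608.11586.

\bibitem{SZ} P.~Souplet, Q.~S.~Zhang, \emph{Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds}, Bull. London Math. Soc. 38 (2006).

\bibitem{SY} J.~Sun, J.~Yang, \emph{Hamilton-type gradient estimates for porous medium and fast diffusion equations on Riemannian manifolds for all exponents}, arXiv:2609.31373.

\bibitem{V2} J.~L.~V\'azquez, \emph{Smoothing and Decay Estimates for Nonlinear Diffusion Equations}, Oxford University Press, 2006.

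\bibitem{V1} J.~L.~V\'azquez, \emph{The Porous Medium Equation. Mathematical Theory}, Oxford University Press, 2007.

\bibitem{W} W.~Wang, \emph{Hamilton--Souplet--Zhang type gradient estimates for porous medium type equations on Riemannian manifolds}, arXiv:1610.02622.

\end{thebibliography}
\end{document}
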